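\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\rg}{\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}

\title{Stable minimal hypersurfaces in a half-space are flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension, hyperplanes are the only connected, properly embedded, stable minimal hypersurfaces contained in a half-space. No assumption is made on the growth of the area or of the curvature. The proof rests on a one-sided curvature estimate and on a gap theorem for subsets of stable hypersurfaces, both with constants independent of the area.
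\end{abstract}

\maketitle

\section{Introduction}

The half-space theorem of Hoffman and Meeks~\cite{HM} states that a connected, properly immersed minimal surface in a half-space of $\bR^3$ is a plane.
This fails in $\bR^{n+1}$ for every $n \geq 3$, because the higher-dimensional catenoid lies between two parallel hyperplanes.
The statement does remain true in all dimensions for entire minimal graphs, by Bombieri-De Giorgi-Miranda~\cite{BDM}, and for area-minimizing boundaries, by Bombieri-Giusti~\cite{BG}.
Both classes consist of stable hypersurfaces, whereas the catenoid is unstable.
This raises the question of whether stability alone is enough.
The difficulty is that graphs and minimizers come with a priori area bounds, while no such bound is available for stable hypersurfaces in high dimensions.
We give an affirmative answer for properly embedded hypersurfaces.

\begin{theorem}\label{thm:main}
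Let $n \geq 3$ and let $M \subset \bR^{n+1}$ be a smooth, connected, properly embedded, stable minimal hypersurface.
If $M$ is contained in a half-space, then $M$ is a hyperplane.
More generally, there is an $\ve_n>0$ such that the same conclusion holds whenever
\begin{equation}\label{eqn:above-cone}
x_{n+1} \geq - \ve_n |X| - K \qquad \text{for every } \; X = (x_1, \dots, x_{n+1}) \in M
\end{equation}
and some constant $K$.
\end{theorem}

In low dimensions, complete two-sided stable minimal hypersurfaces are flat without any confinement.
This is due to do Carmo-Peng~\cite{dCP}, Fischer-Colbrie--Schoen~\cite{FCS}, and Pogorelov~\cite{Pog} in $\bR^3$, to Chodosh-Li~\cite{CL} in $\bR^4$, to Chodosh-Li-Minter-Stryker~\cite{CLMS} in $\bR^5$, and to Mazet~\cite{Maz} in $\bR^6$; for the recent work in $\bR^7$, see the references in~\cite{DSTV}.
Theorem~\ref{thm:main} therefore concerns the dimensions $n \geq 7$, where non-flat stable hypersurfaces exist~\cite{BDG}.

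In these dimensions, the half-space property was known under the assumption of Euclidean area growth.
In that case, every tangent cone at infinity is a hyperplane with finite multiplicity, and the sheeting theorem of Schoen-Simon~\cite{SS} applies; see also Wickramasekera~\cite{Wic} and Bellettini~\cite{Bel}.
The closest earlier result without an area hypothesis is that of Colding-Minicozzi~\cite{CM26}.
They proved that a proper minimal immersion on which $|x_{n+1}|$ grows sublinearly has Euclidean area growth, and deduced a Bernstein theorem for stable hypersurfaces with this property.
Their hypothesis bounds the height from both sides.
Ours bounds it only from below, and we make no attempt to estimate the area of $M$.

Theorem~\ref{thm:main} follows from a local estimate, which also holds under a weaker form of stability.
We say that $M$ is $\delta$-\textbf{stable} if its second fundamental form $A$ satisfies
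\begin{equation}\label{eqn:stability}
\delta \int_M |A|^2 \varphi^2 \leq \int_M |\nabla \varphi|^2
\end{equation}
for every compactly supported Lipschitz function $\varphi$, so stability is the case $\delta=1$.
We denote by $B_r \subset \bR^{n+1}$ and $D_r \subset \bR^n$ the open balls of radius $r$ centered at the origin.

\begin{theorem}\label{thm:one-sided}
For every $n \geq 3$ and $\delta > (1 - \frac{1}{n})^2$, there exist $\ve_0, \sigma_0, C>0$ with the following property.
Let $0<\ve \leq \ve_0$ and let $M$ be a $\delta$-stable minimal hypersurface, properly embedded in $B_R$, with $M \subset \{ x_{n+1} \geq - \ve R \}$.
Suppose that the origin is the lowest point of $M$ on the $x_{n+1}$-axis.
Then, $M$ contains the graph of a smooth function $f : D_{\sigma_0 R} \to \bR$ with $f(0)=0$ and
\[
R^{-1} |f| + |Df| + R \, |D^2 f| \leq C \ve.
\]
\end{theorem}

This is an analogue, for stable hypersurfaces, of the one-sided curvature estimate of Colding-Minicozzi for embedded minimal disks in $\bR^3$~\cite{CM04}.
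We record some consequences.

\begin{corollary}\label{cor:consequences}
Let $n \geq 3$ and $\delta > (1-\frac{1}{n})^2$.
There is a $c = c(n,\delta)>0$ such that every connected, properly embedded, $\delta$-stable minimal hypersurface $M \subset \bR^{n+1}$ other than a hyperplane has the following properties.
\begin{enumerate}[(i)]
\item For every unit vector $e$, it holds that $\limsup_{X \in M, \, |X| \to \infty} \la X, e \rg / |X| \geq c$.
\item The convex hull of $M$ is $\bR^{n+1}$.
\item The hypersurface $M$ meets every hyperplane.
\end{enumerate}
\end{corollary}

The range of $\delta$ is optimal up to $n^{-2}$.
Indeed, the catenoid lies in a slab and is $\delta$-stable for $\delta = \frac{n-2}{n} = (1-\frac{1}{n})^2 - \frac{1}{n^2}$, by Tam-Zhou~\cite{TZ}.

\subsection{Strategy of the proof}

We show that the lowest sheet of $M$ detaches from the rest of the hypersurface, however large the area of the rest may be.
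Allard's theorem can then be applied to this sheet alone.

The detachment criterion is Theorem~\ref{thm:gap}: if the indicator function of a subset of $M$ has small gradient in the negative Sobolev space $H^{-1}$, then the subset is close to a union of connected components.
This is a local and quantitative version of the theorem of Cao-Shen-Zhu~\cite{CSZ} that complete stable hypersurfaces have one end.
Like their argument, it uses the Michael-Simon inequality together with the idea, due to Schoen-Yau~\cite{SY}, of inserting the Bochner formula into the stability inequality.
We use these tools to approximate the indicator function by a harmonic function, in the spirit of the Ne\v{c}as inequality~\cite{Nec}.
Rounding the harmonic function to the values $0$ and $1$ improves the error by a power, and an iteration of De Giorgi type removes the error entirely.
A different De Giorgi iteration on stable hypersurfaces appears in~\cite{Bel}.

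To locate the lowest sheet, we slide cones of slope one from below until they touch $M$, as in the viscosity approach to regularity~\cite{CC, Sav}.
The resulting envelope is a small supersolution of the minimal surface equation, and most of its graph lies in $M$.
We let $\Gamma$ be the part of the contact set where $M$ is nearly horizontal.
A sheet of $M$ can leave $\Gamma$ in two ways.
If it separates from the envelope while still nearly horizontal, then the envelope has a corner, and the total size of these corners is controlled by its mean curvature measure.
If instead it becomes steep, then we pay a curvature term.
We have no bound for $\int |A|^2$, so we do not estimate the perimeter of $\Gamma$.
However, stability does bound $\int |A|^2 |Y|^2$ for every test field $Y$ in the unit ball of $H^1$, which is exactly what an $H^{-1}$ estimate requires.
This estimate is Proposition~\ref{prop:contact-set}.

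\subsection{Connections to other problems}

For area-minimizing boundaries, quantitative connectedness is provided by the Poincar\'e inequality of Bombieri-Giusti~\cite{BG}.
Theorem~\ref{thm:gap} is a partial substitute for stable hypersurfaces, and it may be useful in other questions where area bounds are missing.
Its proof applies equally to proper immersions.
Embeddedness is needed in Proposition~\ref{prop:contact-set}, where it prevents nearly horizontal sheets from crossing, and properness ensures that the sliding cones touch $M$.
Our argument does not decide whether Theorem~\ref{thm:main} holds for immersed or non-proper hypersurfaces.

\section{Preliminaries}\label{sec:preliminaries}

Throughout, we fix $n \geq 3$ and $\delta > \theta^2$, where $\theta := 1 - \frac{1}{n}$.
The letter $C$ denotes constants depending only on $n$ and $\delta$, unless another dependence is displayed.
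Hypersurfaces are smooth, have no boundary, and may be disconnected.
An embedded hypersurface is \textbf{properly embedded} in an open set $U$ if it is a relatively closed subset of $U$.

We write points as $X = (\pi(X), h(X)) \in \bR^n \times \bR$ and set $M_r := M \cap B_r$.
The symbols $\nabla$ and $\Delta$ refer to the induced metric on $M$, while $D$ is the derivative in $\bR^n$.
We denote by $|E|$ the $n$-dimensional measure of a set $E$, and by $\| \cdot \|_p$ the norm of $L^p(M)$.
Since $\nabla^2 h = \la \nu, e_{n+1} \rg A$ for a unit normal $\nu$, we have
\begin{equation}\label{eqn:tilt-gradient}
\bigl| \nabla |\nabla h| \bigr| \leq |A| \qquad \text{a.e. on } \; M.
\end{equation}

We use two classical results on minimal hypersurfaces.
The Michael-Simon inequality~\cite{MS} gives
\begin{equation}\label{eqn:sobolev}
\| \varphi \|_{2^*} \leq C \| \nabla \varphi \|_2, \qquad 2^* := \tfrac{2n}{n-2},
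\end{equation}
for every compactly supported Lipschitz function $\varphi$.
The second is Allard's theorem~\cite{All}, in the following form; see~\cite[Theorem 24.2]{Sim}.

\begin{lemma}\label{lemma:allard}
There is a $\gamma = \gamma(n) \in (0,1)$ such that, for every $\eta>0$, there exists an $\eta' = \eta'(n,\eta)>0$ with the following property.
Let $P$ be a minimal hypersurface, properly embedded in $B_r(p)$, with $p \in P$ and $|P| \leq (1+\eta') |D_r|$.
Then, inside $B_{\gamma r}(p)$, the hypersurface $P$ coincides with the graph of a function $u$ over a hyperplane through $p$, and $r^{-1}|u| + |Du| \leq \eta$.
\end{lemma}

Applying~\eqref{eqn:stability} and~\eqref{eqn:sobolev} to $\varphi = |Y|$, we see that every compactly supported smooth tangent field $Y$ on a $\delta$-stable minimal hypersurface satisfies
\begin{equation}\label{eqn:field-bounds}
\| Y \|_{2^*} + \bigl\| \, |A| \, |Y| \, \bigr\|_2 \leq C \| \nabla Y \|_2.
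\end{equation}
Stability also yields the usual $L^2$ estimates for second derivatives.

\begin{lemma}\label{lemma:hessian}
Let $M$ be a $\delta$-stable minimal hypersurface.
\begin{enumerate}[(i)]
\item Every $\phi \in C_c^{\infty}(M)$ satisfies $\| \nabla^2 \phi \|_2 \leq C \| \Delta \phi \|_2$.
\item If $f$ is harmonic on an open set $U \subset M$ and $\varphi \in C_c^{\infty}(U)$, then $\| \varphi \nabla^2 f \|_2 \leq C \bigl\| \, |\nabla \varphi| \, |\nabla f| \, \bigr\|_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
A trace-free symmetric $n \times n$ matrix $T$ satisfies $|T \xi|^2 \leq \theta |T|^2 |\xi|^2$.
We apply this to $A$ and to the trace-free part of the Hessian.
For every smooth function $\phi$, this gives
\begin{equation}\label{eqn:kato}
|A \nabla \phi|^2 \leq \theta |A|^2 |\nabla \phi|^2, \qquad \bigl| \nabla |\nabla \phi| \bigr| \leq \sqrt{\theta} \, |\nabla^2 \phi| + |\Delta \phi| \quad \text{a.e.}
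\end{equation}
By the Gauss equation, $\textup{Ric}(\xi,\xi) = - |A \xi|^2$.
For compactly supported $\phi$, we integrate the Bochner formula and test~\eqref{eqn:stability} with $|\nabla \phi|$ to obtain
\[
\| \nabla^2 \phi \|_2^2 = \| \Delta \phi \|_2^2 + \| A \nabla \phi \|_2^2 \leq \| \Delta \phi \|_2^2 + \frac{\theta}{\delta} \Bigl( \sqrt{\theta} \, \| \nabla^2 \phi \|_2 + \| \Delta \phi \|_2 \Bigr)^2.
\]
Since $\theta^2/\delta<1$, Young's inequality proves $(i)$.

For $(ii)$, let $I := \| \varphi \nabla^2 f \|_2$ and $J := \| \, |\nabla \varphi| \, |\nabla f| \, \|_2$.
We multiply $\frac{1}{2} \Delta |\nabla f|^2 = |\nabla^2 f|^2 - |A \nabla f|^2$ by $\varphi^2$ and integrate by parts.
Testing~\eqref{eqn:stability} with $\varphi |\nabla f|$ and using~\eqref{eqn:kato}, we find
\[
I^2 \leq \| \varphi A \nabla f \|_2^2 + 2 IJ \leq \frac{\theta}{\delta} \bigl( \sqrt{\theta} \, I + J \bigr)^2 + 2 IJ.
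\]
Hence $I \leq CJ$, as before.
\end{proof}

\section{A gap theorem for subsets of stable hypersurfaces}\label{sec:gap}

In this section, $M$ is a $\delta$-stable minimal hypersurface, properly embedded in $B_2$.
For $0<r \leq 1$ and $w \in L^2(M_r)$, we define the seminorm
\[
[w]_r := \sup \Bigl\{ \int_M w \dv Y \; : \; Y \in C_c^{\infty}(M_r; TM), \; \| \nabla Y \|_2 \leq 1 \Bigr\},
\]
which measures $\nabla w$ in $H^{-1}(M_r)$.
It is non-decreasing in $r$, it vanishes exactly on the functions that are constant on each component of $M_r$, and it satisfies
\begin{equation}\label{eqn:seminorm-L2}
[w]_r \leq \sqrt{n} \, \| w \|_{L^2(M_r)}.
\end{equation}
We also consider the $1$-Lipschitz function $d(t) := \min \{ |t|, |t-1| \}$ and define the \textbf{excess}
\[
E_r(w) := [w]_r + \| d(w) \|_{L^2(M_r)}.
\]
Thus, $E_r(w)=0$ if and only if $w$ is the indicator function of a union of components of $M_r$.

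\begin{lemma}\label{lemma:improvement}
Let $0<\sigma<r \leq 1$ and $w \in L^2(M_r)$, and write $E := E_r(w)$.
Then, there is a $w' \in L^2(M_r)$ with
\[
\| w' - w \|_{L^2(M_r)} \leq C E, \qquad E_{r-\sigma}(w') \leq C \sigma^{-1} E^{1 + \frac{2}{n}}.
\]
\end{lemma}
\begin{proof}
We replace $w$ by a harmonic function, estimate its energy, and then round its values.

\smallskip \noindent \textbf{Step 1: Harmonic approximation.}
Let $z$ be the orthogonal projection of $w$ onto the closure of $\{ \Delta \phi : \phi \in C_c^{\infty}(M_r) \}$ in $L^2(M_r)$, and let $f := w-z$.
Then $f$ is weakly harmonic, hence smooth and harmonic on $M_r$.
For $\phi \in C_c^{\infty}(M_r)$, we take $Y = \nabla \phi$ and use Lemma~\ref{lemma:hessian}$(i)$ to obtain
\[
\int_M z \, \Delta \phi = \int_M w \, \Delta \phi \leq [w]_r \| \nabla^2 \phi \|_2 \leq C E \, \| \Delta \phi \|_2.
\]
Therefore, $\| z \|_{L^2(M_r)} \leq CE$.
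Combined with~\eqref{eqn:seminorm-L2}, this shows that
\begin{equation}\label{eqn:f-bounds}
\| f - w \|_{L^2(M_r)} + [f]_r + \| d(f) \|_{L^2(M_r)} \leq CE.
\end{equation}
In particular, the transition region $T := M_r \cap \{ \frac{1}{4} < f < \frac{3}{4} \}$ has measure
\begin{equation}\label{eqn:transition}
|T| \leq 16 \, \| d(f) \|_{L^2(M_r)}^2 \leq C E^2.
\end{equation}

\smallskip \noindent \textbf{Step 2: The energy of $f$.}
We choose $\eta \in C_c^{\infty}(B_r)$ with $\eta = 1$ on $B_{r - \sigma/2}$ and $|\nabla \eta| \leq C \sigma^{-1}$.
Since $M$ is proper, $Y := \eta^2 \nabla f$ has compact support in $M_r$.
Lemma~\ref{lemma:hessian}$(ii)$, with $\varphi = \eta^2$, gives $\| \nabla Y \|_2 \leq C \sigma^{-1} \| \eta \nabla f \|_2$.
Consequently,
\[
\| \eta \nabla f \|_2^2 = - \int_M f \dv Y \leq [f]_r \| \nabla Y \|_2 \leq C \sigma^{-1} E \, \| \eta \nabla f \|_2,
\]
and we conclude that
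\begin{equation}\label{eqn:energy}
\| \nabla f \|_{L^2(M_{r-\sigma/2})} \leq C \sigma^{-1} E.
\end{equation}

\smallskip \noindent \textbf{Step 3: Rounding.}
We set $w' := \psi(f)$, where $\psi(t) := \min \{ 1, (3t-1)_+ \}$.
Because $|\psi(t) - t| \leq d(t)$ for every $t$, the first assertion follows from~\eqref{eqn:f-bounds}.

Let $Y$ be compactly supported in $M_{r-\sigma}$, with $\| \nabla Y \|_2 \leq 1$.
We have $|\nabla w'| \leq 3 |\nabla f| \one_T$ and $\frac{1}{2} + \frac{1}{2^*} + \frac{1}{n} = 1$.
Thus, H\"older's inequality together with~\eqref{eqn:field-bounds},~\eqref{eqn:transition}, and~\eqref{eqn:energy} yields
\[
\int_M w' \dv Y = - \int_M \la \nabla w', Y \rg \leq 3 \, \| \nabla f \|_{L^2(M_{r-\sigma})} \| Y \|_{2^*} |T|^{\frac{1}{n}} \leq C \sigma^{-1} E^{1+\frac{2}{n}}.
\]
This bounds $[w']_{r-\sigma}$.
For the other term of the excess, we fix a Lipschitz function $\beta : \bR \to [0,1]$ that equals $1$ on $[\frac{1}{3}, \frac{2}{3}]$ and vanishes outside $(\frac{1}{4}, \frac{3}{4})$.
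We also choose $\zeta \in C_c^{\infty}(B_{r-\sigma/2}; [0,1])$ with $\zeta=1$ on $B_{r-\sigma}$ and $|\nabla \zeta| \leq C \sigma^{-1}$.
The function $\varphi := \zeta \beta(f)$ vanishes outside $T$, and $d(w') \leq \varphi$ on $M_{r-\sigma}$.
Using~\eqref{eqn:sobolev}, we obtain
\[
\| d(w') \|_{L^2(M_{r-\sigma})} \leq |T|^{\frac{1}{n}} \| \varphi \|_{2^*} \leq C |T|^{\frac{1}{n}} \Bigl( \| \nabla f \|_{L^2(M_{r-\sigma/2})} + \sigma^{-1} |T|^{\frac{1}{2}} \Bigr) \leq C \sigma^{-1} E^{1+\frac{2}{n}}. \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:gap}
There is an $\ve_1 = \ve_1(n,\delta)>0$ with the following property.
If $\Gamma \subset M$ is measurable and $[\one_{\Gamma}]_1 \leq \ve_1$, then there is a union $P$ of connected components of $M_{1/2}$, possibly empty, such that
\[
\bigl| P \, \triangle \, (\Gamma \cap B_{1/2}) \bigr| \leq C \, [\one_{\Gamma}]_1^2.
\]
\end{theorem}
\begin{proof}
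Let $r_j := \frac{1}{2} + 2^{-j-1}$ and $w_0 := \one_{\Gamma}$.
We apply Lemma~\ref{lemma:improvement} repeatedly, with $(r,\sigma) = (r_j, 2^{-j-2})$.
This produces functions $w_j \in L^2(M_{r_j})$ whose excesses $e_j := E_{r_j}(w_j)$ satisfy
\[
e_0 = [\one_{\Gamma}]_1, \qquad e_{j+1} \leq C_0 \, 2^j e_j^{1+\frac{2}{n}}, \qquad \| w_{j+1} - w_j \|_{L^2(M_{1/2})} \leq C e_j,
\]
where $C_0 = C_0(n,\delta)$.
We choose $\ve_1$ so that $C_0 \ve_1^{2/n} \leq 2^{-n/2}$.
Induction then gives $e_j \leq 2^{-nj/2} e_0$.
Hence, $w_j$ converges in $L^2(M_{1/2})$ to a function $w_{\infty}$ with $\| w_{\infty} - \one_{\Gamma} \|_{L^2(M_{1/2})} \leq C e_0$.
By~\eqref{eqn:seminorm-L2}, the excess $E_{1/2}$ is continuous in $L^2(M_{1/2})$, so $E_{1/2}(w_{\infty}) \leq \lim_j e_j = 0$.
Thus, $w_{\infty} = \one_P$ for a union $P$ of components of $M_{1/2}$, and the estimate follows.
\end{proof}

\section{Flatness of the lowest sheet}\label{sec:lowest-sheet}

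We now construct a set to which Theorem~\ref{thm:gap} applies.
For $0<\ve \leq 1$, we consider minimal hypersurfaces satisfying
\begin{equation}\label{eqn:setting}
M \; \text{ is properly embedded in } \; B_{20}, \qquad 0 \in M \subset \{ h \geq - \ve \}.
\end{equation}
We denote by $\omega$ a positive quantity that depends only on $\ve, n, \delta$ and tends to zero as $\ve \downarrow 0$.
Its value may change from line to line, but it never depends on $M$.

Let $a(p) := p/\sqrt{1+|p|^2}$.
We call a Lipschitz function $v$ a \textbf{supersolution} if $\mu_v := - \dv a(Dv)$ is a non-negative distribution.
In that case, $\mu_v$ is a Radon measure and
\begin{equation}\label{eqn:riesz}
\int \la a(Dv), D \varphi \rg \, dx = \int \varphi \, d \mu_v
\end{equation}
for every compactly supported Lipschitz function $\varphi$.
We define the \textbf{lower envelope} of $M$ by
\[
v(x) := \inf_{X \in M} \bigl( h(X) + |x - \pi(X)| \bigr).
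\]
This function is $1$-Lipschitz, with $- \ve \leq v(x) \leq |x|$ and $v \circ \pi \leq h$ on $M$.
Its nearly horizontal contact set is
\[
\Gamma := \bigl\{ X \in M \; : \; \pi(X) \in D_2, \quad h(X) = v(\pi(X)), \quad |\nabla h|(X) \leq \tfrac{1}{8} \bigr\}.
\]

\begin{lemma}\label{lemma:envelope}
Let $M$ be a minimal hypersurface satisfying~\eqref{eqn:setting}.
\begin{enumerate}[(i)]
\item The function $v$ is a supersolution in $D_8$, with
\[
\sup_{D_2} |v| + \int_{D_2} |Dv|^2 \, dx + \mu_v(D_{3/2}) \leq \omega.
\]
\item For a.e. $x \in D_2$ with $(x,v(x)) \notin M$, we have $|Dv(x)| = 1$.
\item It holds that $|D_2 \setminus \pi(\Gamma)| \leq \omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $z \in D_8$.
A point $X = (y,t) \in M$ with $t + |z-y| \leq 8$ has $t \geq -1$, hence $|t| + |z-y| \leq 10$ and $|X| \leq 18$.
Since $v(z)<8$ and $M$ is proper, the infimum defining $v(z)$ is attained at some $X = (y,t) \in M \cap \overline{B}_{18}$.
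The minimizing property gives $s + |\xi| \geq 0$ for every $(\xi,s) \in T_X M$, so $T_X M$ is a graph of slope at most one over $\bR^n$.

The points of $M \cap \overline{B}_{18}$ with slope at most one form a compact set.
Therefore, there are $r_0, L>0$, depending on $M$ but not on $z$, such that $M$ contains the graph of a solution $u_X : D_{r_0}(y) \to \bR$ of the minimal surface equation with $u_X(y) = t$ and $|Du_X| + |D^2 u_X| \leq L$.
By the definition of $v$, the translated solution
\[
\phi_z(x) := u_X(x-z+y) + |z-y|
\]
satisfies $\phi_z \geq v$ on $D_{r_0}(z)$, with equality at $z$.
Property $(i)$ now follows from Lemmas~\ref{lemma:infimum} and~\ref{lemma:small-supersolution}.

Suppose next that $v$ is differentiable at $z \in D_2$.
If $y \neq z$, then $x \mapsto t + |x-y|$ touches $v$ from above at $z$, so $|Dv(z)|=1$.
If $y=z$, then $X = (z,v(z)) \in M$ and $|\nabla h|(X) \leq |Du_X(z)| = |Dv(z)|$.
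This proves $(ii)$.
It also shows that a.e. $z \in D_2$ with $|Dv(z)| \leq \frac{1}{8}$ belongs to $\pi(\Gamma)$.
Hence, $(iii)$ follows from $(i)$ and Chebyshev's inequality.
\end{proof}

\begin{proposition}\label{prop:contact-set}
If $M$ is a $\delta$-stable minimal hypersurface satisfying~\eqref{eqn:setting}, then $[\one_{\Gamma}]_1 \leq \omega$.
\end{proposition}
\begin{proof}
We approximate $\one_{\Gamma}$ by Lipschitz functions $w_{\tau}$ and estimate the two parts of their gradient separately.
Constants depending on $M$ will appear only in terms that vanish as $\tau \downarrow 0$.

\smallskip \noindent \textbf{Step 1: A graphical neighborhood of $\Gamma$.}
The set $\mathcal{K} := M \cap \{ |\pi| \leq 2, \; h \leq 3 \}$ is compact.
There is a $\tau_0 = \tau_0(M) \in (0,1]$ such that any two distinct points $X, X' \in \mathcal{K}$ satisfy
\begin{equation}\label{eqn:separation}
\pi(X) = \pi(X'), \quad |\nabla h|(X) \leq \tfrac{1}{3} \qquad \implies \qquad |h(X) - h(X')| \geq \tau_0.
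\end{equation}
Otherwise, a sequence of such pairs would converge to a single point of $M$ with non-vertical tangent plane.
This is impossible, because the embedded hypersurface $M$ is a single graph near that point.

Let $g := h - v \circ \pi \geq 0$, and consider the open set
\[
N := M \cap \bigl\{ |\pi| < 2, \quad |\nabla h| < \tfrac{1}{3}, \quad g < \tau_0 \bigr\}, \qquad \Gamma \subset N \subset \mathcal{K}.
\]
By~\eqref{eqn:separation}, $\pi$ is injective on $N$.
Thus, $N$ is the graph of a solution $u$ of the minimal surface equation on an open set $O \subset D_2$, with $|Du| \leq \frac{1}{2}$.
We identify functions on $N$ with functions on $O$, so that $g = u-v$.
The area element of $N$ is at most $2 \, dx$, so Lemma~\ref{lemma:envelope}$(iii)$ gives
\begin{equation}\label{eqn:N-minus-Gamma}
|N \setminus \Gamma| \leq 2 \, |D_2 \setminus \pi(\Gamma)| \leq \omega.
\end{equation}
If $x \in O$ and $g(x)>0$, then~\eqref{eqn:separation} shows that $(x,v(x)) \notin M$.
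By Lemma~\ref{lemma:envelope}$(ii)$, we deduce that
\begin{equation}\label{eqn:corner}
|Dg| \geq \tfrac{1}{2} \qquad \text{a.e. on } \; O \cap \{ g>0 \}.
\end{equation}

For $0<\tau<\tau_0$, we define on $M \cap \{ |\pi|<2 \}$ the locally Lipschitz functions
\[
\chi := \min \bigl\{ 1, (2 - 8 |\nabla h|)_+ \bigr\}, \qquad w_{\tau} := \chi \, (1 - g/\tau)_+.
\]
Then $0 \leq w_{\tau} \leq 1$, with $w_{\tau} = 1$ on $\Gamma$ and $w_{\tau} = 0$ outside $N$.
Moreover, $\nabla \chi = 0$ a.e. on $\Gamma$ and $\nabla g = 0$ a.e. on $\{ g=0 \}$.
Using~\eqref{eqn:tilt-gradient}, we therefore obtain
\begin{equation}\label{eqn:gradient-w}
|\nabla w_{\tau}| \leq \tau^{-1} \chi \, |\nabla g| \, \one_{N \cap \{ 0<g<\tau \}} + 8 \, |A| \, \one_{N \setminus \Gamma} \qquad \text{a.e.}
\end{equation}

\smallskip \noindent \textbf{Step 2: The corners of the envelope.}
We claim that
\begin{equation}\label{eqn:collar}
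\limsup_{\tau \downarrow 0} \frac{1}{\tau} \int_{N \cap B_1 \cap \{ 0<g<\tau \}} \chi \, |\nabla g| \leq C \mu_v(D_{3/2}) \leq \omega.
\end{equation}
Let $O_{\tau} := O \cap \{ 0<g<\tau \}$.
These sets decrease to the empty set as $\tau \downarrow 0$, so $|O_{\tau}| \to 0$.
We fix $\zeta \in C_c^{\infty}(D_{3/2};[0,1])$ with $\zeta=1$ on $D_1$.
The function $\zeta w_{\tau}$ is supported in the compact subset $M \cap \{ |\pi| \leq \frac{3}{2}, \; |\nabla h| \leq \frac{1}{4}, \; g \leq \tau \}$ of $N$.
Hence, it defines a compactly supported Lipschitz function on $O$, which we extend by zero.
We use it in~\eqref{eqn:riesz} and in the equation $\dv a(Du)=0$, and subtract.
Since $Du = Dv$ a.e. on $\{ g=0 \}$ and $w_{\tau} = 0$ on $\{ g \geq \tau \}$, this gives
\[
\int_{O_{\tau}} \Bigl\la a(Dv) - a(Du), \; \frac{\zeta \chi}{\tau} (Dv - Du) + \Bigl( 1 - \frac{g}{\tau} \Bigr) D(\zeta \chi) \Bigr\rg \, dx = \int \zeta w_{\tau} \, d\mu_v \leq \mu_v(D_{3/2}).
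\]
For $|p|, |q| \leq 1$, we have $\la a(p) - a(q), p-q \rg \geq 2^{-3/2} |p-q|^2$.
Also, $|D(\zeta \chi)| \leq C(M)$ on $O$, because $|A|$ is bounded on $\mathcal{K}$.
It follows that
\[
\frac{1}{\tau} \int_{O_{\tau} \cap D_1} \chi \, |Dg|^2 \, dx \leq C \mu_v(D_{3/2}) + C(M) \, |O_{\tau}|.
\]
By~\eqref{eqn:corner}, we have $|\nabla g| \leq |Dg| \leq 2 |Dg|^2$ a.e. on $O_{\tau}$.
Letting $\tau \downarrow 0$ and using Lemma~\ref{lemma:envelope}$(i)$ proves~\eqref{eqn:collar}.

\smallskip \noindent \textbf{Step 3: The negative Sobolev estimate.}
Let $Y \in C_c^{\infty}(M_1;TM)$ satisfy $\| \nabla Y \|_2 \leq 1$.
For $\Lambda \geq 1$, the truncated field $Y_{\Lambda} := \min \{ 1, \Lambda/|Y| \} \, Y$ is Lipschitz, with $|Y_{\Lambda}| = \min \{ |Y|, \Lambda \}$ and $|\nabla Y_{\Lambda}| \leq |\nabla Y|$.
We decompose
\[
\int_{\Gamma} \dv Y = \int_{M_1} (\one_{\Gamma} - w_{\tau}) \dv Y + \int_{M_1} w_{\tau} \dv (Y - Y_{\Lambda}) - \int_{M_1} \la \nabla w_{\tau}, Y_{\Lambda} \rg.
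\]
The first term is at most $C |N \setminus \Gamma|^{1/2}$.
The second is at most $C \, |\{ |Y|>\Lambda \}|^{1/2} \leq C \Lambda^{-1}$, by the $L^{2^*}$ bound in~\eqref{eqn:field-bounds}.
By~\eqref{eqn:gradient-w}, the third is at most
\[
\frac{\Lambda}{\tau} \int_{N \cap B_1 \cap \{ 0<g<\tau \}} \chi \, |\nabla g| + 8 \, \bigl\| \, |A| \, |Y| \, \bigr\|_2 \, |N \setminus \Gamma|^{\frac{1}{2}}.
\]
We let $\tau \downarrow 0$ and apply~\eqref{eqn:field-bounds},~\eqref{eqn:N-minus-Gamma}, and~\eqref{eqn:collar}.
Taking the supremum over $Y$, we arrive at
\[
[\one_{\Gamma}]_1 \leq \Lambda \omega + C \Lambda^{-1} \qquad \text{for every } \; \Lambda \geq 1,
\]
where $\omega$ is independent of $\Lambda$.
The choice $\Lambda = 1 + \omega^{-1/2}$ proves the assertion.
\end{proof}

\subsection{The one-sided estimate}

We can now combine Proposition~\ref{prop:contact-set} with the gap theorem.

\begin{proof}[Proof of Theorem~\ref{thm:one-sided}]
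After rescaling to $R=20$ and renaming $20 \ve$ as $\ve$, we may assume~\eqref{eqn:setting}.
In what follows, $\ve$ is small in terms of $n$ and $\delta$ only.

\smallskip \noindent \textbf{Step 1: A graphical sheet.}
By Proposition~\ref{prop:contact-set} and Theorem~\ref{thm:gap}, there is a union $P$ of components of $M_{1/2}$ with
\begin{equation}\label{eqn:P-Gamma}
\bigl| P \, \triangle \, (\Gamma \cap B_{1/2}) \bigr| \leq \omega.
\end{equation}
In particular, $P$ is a minimal hypersurface, properly embedded in $B_{1/2}$.
Since $\Gamma$ lies in the graph of $v$, Lemma~\ref{lemma:envelope}$(i)$ gives
\[
|P| \leq \int_{D_{1/2}} \sqrt{1+|Dv|^2} \, dx + \omega \leq |D_{1/2}| + \omega.
\]
For $0<r<\frac{1}{4}$, the same lemma shows that the part of $\Gamma$ over $D_r$ lies in $B_{r+\omega}$ and has measure at least $|D_r| - \omega$.
Letting $r$ tend to zero slowly enough with $\ve$, we deduce from~\eqref{eqn:P-Gamma} that $P$ contains a point $p$ with $|p| \leq \omega$.

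We apply Lemma~\ref{lemma:allard} to $P$ in the ball $B_{1/2 - |p|}(p)$.
Inside $B_{\gamma/4}(p)$, it follows that $P$ is a graph with $C^1$ norm at most $\omega$ over a hyperplane through $p$.
Because $P \subset \{ h \geq - \ve \}$ and $|p| \leq \omega$, this hyperplane makes an angle at most $\omega$ with the horizontal one.
Hence, for a dimensional constant $\rho \in (0, \frac{1}{8})$, there is a solution $f : D_{2 \rho} \to \bR$ of the minimal surface equation with
\[
|f| + |Df| \leq \omega, \qquad P \cap B_{\rho} \subset \textup{graph} \, f \subset P.
\]

\smallskip \noindent \textbf{Step 2: The sheet contains the origin.}
The origin is the lowest point of $M$ on the vertical axis, so $f(0) \geq 0$.
Suppose that $f(0)>0$.
Then, the set
\[
Q := M_{\rho} \cap \{ h < f \circ \pi \} = (M_{\rho} \setminus P) \cap \{ h \leq f \circ \pi \}
\]
contains the origin.
The first description shows that $Q$ is open in $M$, and the second that it is closed in $B_{\rho}$.
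Thus, $\frac{20}{\rho} Q$ is a minimal hypersurface satisfying~\eqref{eqn:setting}, with $20 \ve/\rho$ in place of $\ve$.
Applying Lemma~\ref{lemma:envelope}$(iii)$ to it, we obtain $|D_{\rho/10} \setminus \pi(Q)| \leq \omega$.

For $x \in D_{\rho/10} \cap \pi(Q)$, the envelope of $M$ satisfies $v(x) < f(x)$, so $(x,f(x)) \in P \setminus \Gamma$.
Therefore, $|P \setminus \Gamma| \geq |D_{\rho/10}| - \omega$.
This contradicts~\eqref{eqn:P-Gamma} for small $\ve$, and we conclude that $f(0)=0$.

\smallskip \noindent \textbf{Step 3: The linear estimate.}
The function $f + \ve \geq 0$ solves the minimal surface equation in $D_{2\rho}$, has gradient at most one, and equals $\ve$ at the origin.
The Harnack inequality~\cite[Theorem 8.20]{GT} gives $|f| \leq C \ve$ on $D_{\rho}$.
The interior estimates for uniformly elliptic equations then give $|Df| + |D^2 f| \leq C \ve$ on $D_{\rho/2}$.
The theorem follows, with $\sigma_0 = \rho/40$.
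\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We give the argument for $\delta$-stable hypersurfaces, with the constant $\ve_n := \frac{1}{2} \min \{ \ve_0, 1 \}$ then also depending on $\delta$.
After a rotation, a hypersurface in a half-space satisfies~\eqref{eqn:above-cone}, so it suffices to assume this condition.

Consider a vertical line that meets $M$.
Its intersection with $M$ is closed, and it is bounded below by~\eqref{eqn:above-cone}, so it has a lowest point.
We translate this point to the origin, which only changes the constant $K$.
For every large $R$, we then have $M_R \subset \{ x_{n+1} \geq - \ve_0 R \}$.
By Theorem~\ref{thm:one-sided}, $M$ contains the graph of a function $f_R : D_{\sigma_0 R} \to \bR$ with
\[
f_R(0)=0, \qquad |Df_R| \leq C, \qquad |D^2 f_R| \leq C R^{-1}.
\]
Along a sequence $R \to \infty$, these functions converge locally uniformly to a linear function.
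Since $M$ is closed, it contains a hyperplane.
This hyperplane is open and closed in the connected hypersurface $M$, so the two coincide.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:consequences}]
Let $c$ be the constant $\ve_n$ of the preceding proof.
If $(i)$ failed for some $e$, then $\la X, -e \rg \geq - c |X| - K$ would hold on $M$ for some $K$, and $M$ would be a hyperplane.
By $(i)$, every non-zero linear function is unbounded above and below on $M$.
This proves $(ii)$, since every proper convex subset of $\bR^{n+1}$ lies in a half-space.
It also proves $(iii)$, since $M$ is connected.
\end{proof}

\appendix

\section{Estimates for supersolutions}\label{app:supersolutions}

This appendix contains the two facts about the minimal surface equation that were used in Lemma~\ref{lemma:envelope}.
Both follow from standard arguments.

\begin{lemma}\label{lemma:infimum}
Let $v : D_8 \to \bR$ be Lipschitz and let $r_0, L>0$.
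Suppose that, for every $z \in D_8$, there is a smooth solution $\phi_z$ of the minimal surface equation on $D_{r_0}(z)$ with
\[
|D\phi_z| + |D^2 \phi_z| \leq L, \qquad \phi_z(z) = v(z), \qquad \phi_z \geq v \quad \text{on } \; D_{r_0}(z) \cap D_8.
\]
Then, $v$ is a supersolution in $D_8$.
\end{lemma}
\begin{proof}
We first check that the minimum of two supersolutions $v_1, v_2$ is a supersolution.
Let $\varphi \geq 0$ be a test function and, for $t>0$, let $\kappa := \min \{ 1, (v_2-v_1)_+/t \}$.
We test the inequality for $v_1$ with $\kappa \varphi$ and the one for $v_2$ with $(1-\kappa) \varphi$.
Adding them and using the monotonicity of $a$, we obtain
\[
\int \bigl\la \kappa \, a(Dv_1) + (1-\kappa) \, a(Dv_2), D\varphi \bigr\rg \, dx \geq \int \varphi \, \bigl\la a(Dv_2) - a(Dv_1), D\kappa \bigr\rg \, dx \geq 0.
\]
As $t \downarrow 0$, the left-hand side converges to $\int \la a(D \min \{ v_1, v_2 \}), D \varphi \rg \, dx$, which proves the claim.

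Now let $U \subset D_8$ be a ball of diameter less than $r_0$, and let $\{ z_i \}$ be dense in $U$.
The functions $v_j := \min_{i \leq j} \phi_{z_i}$ are $L$-Lipschitz supersolutions on $U$ that agree with $v$ at $z_1, \dots, z_j$.
Hence, they converge uniformly to $v$.
Since each $v_j - \frac{L}{2} |x|^2$ is concave, we also have $Dv_j \to Dv$ a.e.
By dominated convergence, $v$ is a supersolution in $U$.
A partition of unity gives the result in $D_8$.
\end{proof}

\begin{lemma}\label{lemma:small-supersolution}
Let $0<\ve \leq 1$ and let $v$ be a $1$-Lipschitz supersolution in $D_8$, with $v \geq - \ve$ and $v(0) \leq 0$.
Then,
\[
\sup_{D_3} |v| + \| Dv \|_{L^2(D_2)} + \mu_v(D_{3/2}) \leq C \ve^{\frac{1}{n+1}}.
\]
\end{lemma}
\begin{proof}
The function $V := v + \ve \geq 0$ satisfies $\dv (b \, DV) \leq 0$, where $b := (1+|Dv|^2)^{-1/2} \in [2^{-1/2},1]$.
The weak Harnack inequality~\cite[Theorem 8.18]{GT} gives
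\[
\int_{D_4} V \, dx \leq C \inf_{D_2} V \leq C \ve.
\]
Let $m := \sup_{D_3} V \leq 4$.
Since $V$ is $1$-Lipschitz, it is at least $m/2$ on a ball of radius $m/4$ inside $D_4$.
Therefore, $m^{n+1} \leq C \ve$, which bounds the first term.
Next, we take $\zeta \in C_c^{\infty}(D_3)$ with $\zeta=1$ on $D_2$ and use the test function $\zeta^2(m-V) \geq 0$.
This yields
\[
\int b \, \zeta^2 |DV|^2 \, dx \leq 2m \int b \, |\zeta| \, |DV| \, |D\zeta| \, dx,
\]
so $\| Dv \|_{L^2(D_2)} \leq Cm$.
Finally, applying~\eqref{eqn:riesz} to a non-negative cutoff function that is supported in $D_2$ and equals $1$ on $D_{3/2}$ shows that $\mu_v(D_{3/2}) \leq C \| Dv \|_{L^2(D_2)}$.
\end{proof}

\end{document}
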